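\documentclass[12pt,leqno,letterpaper,fleqn]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator*{\avg}{avg}

\title[Discrete improving estimates via entropy]{An elementary proof of improving estimates for discrete polynomial averages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42A45; Secondary 11B30, 94A17}
\keywords{improving estimate, discrete average, moment curve, entropy}

\begin{document}

\begin{abstract}
Han, Kova\v{c}, Lacey, Madrid, and Yang proved $\ell^p$-improving inequalities for averages along an integer-valued polynomial and along the discrete moment curve. Their argument rests on the sharp form of Vinogradov's mean value theorem and on the circle method. We give a short proof that uses neither, and has no exponential sums at all. The main step is an induction on scales built from the chain rule for entropy and one Vandermonde determinant. The same proof yields the optimal open range of exponents for the moment curve, and constants that depend on the polynomial only through its degree.
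\end{abstract}

\maketitle

\section{Introduction}

We study two families of discrete averages. Fix $d\geq2$ and an integer-valued polynomial $P$ of degree $d$. Write $[N]:=\{1,\ldots,N\}$, $\gamma(t):=(t,t^2,\ldots,t^d)$, and $D:=d(d+1)/2$. For functions on $\Z$ and on $\Z^d$, respectively, put
\[
A_Nf(x):=\frac1N\sum_{t\in[N]}f(x+P(t)),\qquad
\widetilde A_Nf(x):=\frac1N\sum_{t\in[N]}f(x+\gamma(t)).
\]
The question is for which $1\leq p\leq q\leq\infty$ one has, for every $N$,
\begin{align}
\|A_Nf\|_{\ell^q(\Z)}&\lesssim N^{-d(\frac1p-\frac1q)}\|f\|_{\ell^p(\Z)},\label{e:poly}\\
\|\widetilde A_Nf\|_{\ell^q(\Z^d)}&\lesssim N^{-D(\frac1p-\frac1q)}\|f\|_{\ell^p(\Z^d)}.\label{e:curve}
\end{align}
Constants implied by $\lesssim$ and $O(\cdot)$ may depend on $d$ and on the exponents, but never on $N$, on $f$, or on the coefficients of $P$. The answers are triangles of the form
\[
\mathcal T_s:=\big\{(p,q)\,:\,\tfrac1q\leq\tfrac1p,\ \tfrac sq>\tfrac{s-1}p,\ \tfrac{s-1}q>\tfrac sp-1\big\},\qquad s>1.
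\]
These shrink as $s$ grows, and $\mathcal T_s$ meets the line $q=p'$ in $2-1/s<p\leq2$.

Han, Kova\v{c}, Lacey, Madrid, and Yang \cite{HKLMY} proved three theorems. The first gives \eqref{e:poly} on $\mathcal T_2$ for quadratics with non-negative integer coefficients. The other two give \eqref{e:poly} and \eqref{e:curve} on $\mathcal T_{D+1/2}$ for $d\geq3$, which on the line $q=p'$ means $2-2/(d^2+d+1)<p\leq2$. Our three statements contain theirs.

\begin{theorem}\label{t:quad}
If $d=2$, then \eqref{e:poly} holds for all $(p,q)\in\mathcal T_2$.
\end{theorem}

\begin{theorem}\label{t:poly}
For every $d\geq2$, inequality \eqref{e:poly} holds for all $(p,q)\in\mathcal T_D$.
\end{theorem}

\begin{theorem}\label{t:curve}
For every $d\geq2$, inequality \eqref{e:curve} holds for all $(p,q)\in\mathcal T_D$.
\end{theorem}

The range in Theorem~\ref{t:curve} is optimal apart from its boundary; see \S\ref{s:examples}. Both this range and the uniformity in $P$ were left open in \cite{HKLMY}.

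The proof in \cite{HKLMY} for $d\geq3$ is a brief application of the Hausdorff--Young inequality, but its input is deep. It needs the main conjecture in Vinogradov's mean value theorem, proved by Wooley \cite{W} for $d=3$ and by Bourgain, Demeter, and Guth \cite{BDG} in higher degree; the shortest proof we know is \cite{GLYZ}. It also needs the circle method, to remove a factor $N^\varepsilon$. The quadratic case relies on the fractional integral bounds of Stein and Wainger \cite{SW}; see also \cite{HLY}. Later, Dasu, Demeter, and Langowski \cite{DDL} obtained the case $d=2$ of Theorem~\ref{t:curve}. Dendrinos, Hughes, and Vitturi \cite{DHV} and Hughes \cite{Hu} found elementary proofs of estimates at other exponents, which for $d\geq3$ lie outside $\mathcal T_D$.

We quote only the standard interpolation theorems, the basic rules for Shannon entropy, and the fact that there are $\gtrsim M^{1/2}$ primes up to $M\geq2$. The plan is as follows. Sorting $t$ modulo $u$ breaks the problem for $\gamma$ into $u^{D+1}$ copies of itself, each of length $N/u$. Induction on $N$ succeeds if a nearly extremal example is spread evenly among the copies. In \S\ref{s:entropy} a random walk of $d$ steps shows that it is spread well enough to lose only $N^\varepsilon$. Nearly extremal sets are therefore almost dense. In \S\ref{s:eps} we deduce that they are spread almost perfectly for some prime $u$, which removes the loss.

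Several ingredients are borrowed. The congruences in \S\ref{s:entropy} come from the $p$-adic method of Linnik \cite{L} and Karatsuba \cite{Ka}; see \cite{CHLMRY} for a modern account. The walk is an entropy form of Christ's method of refinements \cite{Ch}, which was brought to discrete problems in \cite{O,Ki,DHV}. The exclusion of degenerate steps follows the broad--narrow idea of Bourgain and Guth \cite{BG}, and the passage between norm inequalities and entropy is in the spirit of \cite{CC}. The variance bound in \S\ref{s:eps} is a large sieve inequality of Tur\'an--Kubilius type. The count in \S\ref{s:quad} is Garaev's argument for convex sequences \cite{Ga}, presented as the method of lucky pairs in \cite{BHR}; the bound is also a known consequence of the Szemer\'edi--Trotter theorem. What appears to be new is the way these are combined in \S\S\ref{s:entropy}--\ref{s:eps}.

\section{Relating averages to incidences}

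For finite sets $E,F$, contained in $\Z$ in the first line and in $\R^d$ in the second, let
\begin{align*}
J_N^P(E,F)&:=\#\{(x,t)\in E\times[N]:x+P(t)\in F\},\\
J_N(E,F)&:=\#\{(x,t)\in E\times[N]:x+\gamma(t)\in F\}.
\end{align*}
We call the pairs being counted \emph{incidences}. Both counts are at most $N\min(|E|,|F|)\leq N(|E||F|)^{1/2}$.

\begin{proposition}\label{p:interp}
Let $s>1$. Suppose that for each $\frac12<\theta<\frac s{2s-1}$ and all finite $E,F\subset\Z^d$,
\begin{equation}\label{e:sets}
J_N(E,F)\lesssim N^{1-D(2\theta-1)}(|E||F|)^\theta .
\end{equation}
Then \eqref{e:curve} holds on $\mathcal T_s$. Likewise, \eqref{e:poly} on $\mathcal T_s$ follows from the same bound for $J_N^P$, with $d$ in place of $D$.
\end{proposition}

\begin{proof}
As $J_N(E,F)=N\langle\widetilde A_N\one_F,\one_E\rangle$, the hypothesis is the restricted weak type form of \eqref{e:curve} at $1/p=\theta$, $q=p'$. Marcinkiewicz interpolation between two values of $\theta$ turns it into the strong type bound, with the same power of $N$ because that power is affine in $\theta$. Riesz--Thorin interpolation with $\|\widetilde A_N\|_{\ell^r\to\ell^r}\leq1$, $1\leq r\leq\infty$, fills in the triangle. The argument for $A_N$ is identical.
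\end{proof}

We also record the self-similarity of $\gamma$. For $\xi\in\Z$, the binomial theorem provides a triangular integer matrix $G_\xi$, with ones on the diagonal, such that $G_\xi(\gamma(t)-\gamma(\xi))=\gamma(t-\xi)$. Given an integer $u\geq1$, put $L:=G_\xi^{-1}\operatorname{diag}(u,u^2,\ldots,u^d)$. Then
\begin{equation}\label{e:rescale}
y=x+\gamma(\xi+ut')\quad\Longleftrightarrow\quad L^{-1}(y-\gamma(\xi))=L^{-1}x+\gamma(t').
\end{equation}
The lattice
\[
\Lambda(\xi,u):=L\Z^d=\{v\in\Z^d: u^j\text{ divides }(G_\xi v)_j\text{ for }1\leq j\leq d\}
\]
has index $u^D$ in $\Z^d$. It contains $u^d\Z^d$, and it contains $\gamma(t)-\gamma(\xi)$ whenever $t\equiv\xi\pmod u$. Residues modulo $u$ will be represented by $\xi\in\{1-u,\ldots,0\}$, so that $t=\xi+ut'\in[N]$ forces $t'\in[\lceil N/u\rceil]$.

\section{Quadratic polynomials}\label{s:quad}

\begin{proof}[Proof of Theorem~\ref{t:quad}]
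We show that
\begin{equation}\label{e:lucky}
J_N^P(E,F)\leq8N^{1/3}(|E||F|)^{2/3}.
\end{equation}
Geometric means with the trivial bound then give the hypothesis of Proposition~\ref{p:interp} with $s=2$.

After possibly swapping $E$ with $F$ and $P$ with $-P$, we have $1\leq|E|\leq|F|$. Let $r:=(N|F|^2/|E|)^{1/3}\geq1$. Split $[N]$ into at most two intervals on which $P$ is strictly monotone, and consider one of them. For $x\in E$, list the $t_1<t_2<\cdots$ in this interval for which $y_i:=x+P(t_i)\in F$. Let $g_i\geq1$ be the distance between the positions of $y_i$ and $y_{i+1}$ in the increasing enumeration of $F$. The $g_i$ sum to at most $|F|$, and the gaps $t_{i+1}-t_i$ sum to at most $N$. So all but at most $2r+1$ indices $i$ satisfy
\[
g_i\leq|F|/r\quad\text{and}\quad t_{i+1}-t_i\leq N/r .
\]
The triple $(y_i,g_i,t_{i+1}-t_i)$ determines $y_{i+1}-y_i=P(t_{i+1})-P(t_i)$. Since $P$ is quadratic, it then determines $t_i$, and hence $x$. Thus the interval contributes at most $(2r+1)|E|+N|F|^2/r^2\leq4r|E|$ incidences, which proves \eqref{e:lucky}.
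\end{proof}

For $P(t)=at^2+bt+c$ with non-negative integer coefficients, \cite{HKLMY} states the $\ell^p\to\ell^{p'}$ bound with the factor $N^{-1}(2aN+b)^{1-2\sigma}$, where $\sigma=1/p-1/p'<1/3$. This factor is at least $N^{-2\sigma}$, so that form follows as well.

\section{Reduction to an entropy inequality}\label{s:entropy}

\begin{proposition}\label{p:crit}
For $0<\varepsilon<1$ and all finite $E,F\subset\R^d$,
\[
J_N(E,F)^{2D-1}\lesssim_\varepsilon N^{D-1+\varepsilon}(|E||F|)^D .
\]
\end{proposition}

\begin{proof}
Put $\eta:=\varepsilon/(2D^2)$ and fix a prime $m>d$ with $\log_m2\leq\eta^2$. Entropy $\HH$, mutual information $\II$, and $\log$ are all taken to base $m$.

A \emph{configuration of length $m^n$} is a random pair $(X,T)\in\R^d\times[m^n]$ taking finitely many values. We set $Y:=X+\gamma(T)$ and note that any two of $X,Y,T$ determine the third. Define
\begin{align*}
\Psi&:=D\,\HH(T\mid X)+D\,\HH(T\mid Y)-\HH(X,T)\\
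&\phantom{:}=(2D-1)\HH(X,T)-D\,\HH(X)-D\,\HH(Y),
\end{align*}
and let $\Phi(n)\leq2Dn$ be the supremum of $\Psi$ over configurations of length $m^n$. If $N\leq m^n<mN$ and $(X,T)$ is a uniformly chosen incidence, then
\[
(2D-1)\log J_N(E,F)-D\log(|E||F|)\leq\Psi\leq\Phi(n).
\]
So it suffices to bound $\Phi(n)-(D-1+\varepsilon)n$ from above. Call $n\geq1$ a \emph{record} if this quantity is at least as large as at all smaller $n\geq0$, that is,
\begin{equation}\label{e:record}
\Phi(n-h)\leq\Phi(n)-(D-1+\varepsilon)h,\qquad1\leq h\leq n.
\end{equation}
We will show that there are only finitely many records.

Two observations are needed. First, if $T$ lies in a single class modulo $m^h$, where $h\leq n$, then $\Psi\leq\Phi(n-h)$ by \eqref{e:rescale}. Second, let $Z$ be any function of $(X,T)$, and let $\Psi_Z$ be the average value of $\Psi$ after conditioning on $Z$. The chain rule, applied to each of the three terms of $\Psi$, gives
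\begin{equation}\label{e:chain}
\Psi=\Psi_Z+D\,\HH(Z\mid X)+D\,\HH(Z\mid Y)-\HH(Z).
\end{equation}

Fix a record $n$ and a configuration of length $m^n$ with $\Psi\geq\Phi(n)-\log2$.

\smallskip
\noindent\emph{Step 1: the residue of $T$ modulo $m$ cannot be guessed.}
Let $g$ be any integer-valued function, and let $w$ be the probability that $T\equiv g(X)\pmod m$. Let $Z$ be the residue of $T$ modulo $m$ on this event, and a dummy symbol off it. Then $\HH(Z\mid X)\leq\log2$ and $\HH(Z\mid Y)\leq\HH(Z)\leq\log2+w$. Also,
\[
\Psi_Z\leq(1-w)\Phi(n)+w\Phi(n-1)\leq\Phi(n)-(D-1+\varepsilon)w .
\]
Substituting into \eqref{e:chain} gives $\varepsilon w\leq2D\log2$, and so $w\leq\eta/D$. The same holds with $Y$ in place of $X$.

\smallskip
\noindent\emph{Step 2: choice of a scale.}
Let
\[
\kappa(h):=\HH(T\bmod m^h\mid X)+\HH(T\bmod m^h\mid Y)\in[0,2h].
\]
Choose $h$ to minimize $\kappa(h)/h+\eta\ln h$ over the integers $h\geq1/\eta$. Comparison with $\lceil1/\eta\rceil$ shows that $h\leq\lceil1/\eta\rceil e^{2/\eta}$. Comparison with $rh$ shows that $\kappa(rh)\geq r\kappa(h)-\eta rh\ln r$, whence
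\begin{equation}\label{e:scale}
\sum_{r=1}^d\kappa(rh)\geq D\kappa(h)-D\eta h\ln d .
\end{equation}
It remains to prove that $n<h$. Suppose instead that $h\leq n$. Let $u:=m^h$, let $\xi$ be the residue of $T$ modulo $u$, and set
\[
Z:=\big(\xi,\ X+\Lambda(\xi,u)\big).
\]
This carries the same information as $(\xi,Y+\Lambda(\xi,u))$. Hence $\HH(Z\mid X)+\HH(Z\mid Y)=\kappa(h)$, and \eqref{e:chain} gives
\begin{equation}\label{e:main}
\Psi\leq\Phi(n-h)+D\kappa(h)-\HH(Z).
\end{equation}

\smallskip
\noindent\emph{Step 3: a lower bound for $\HH(Z)$.}
Start a walk at $X_0:=X$, with $T_0:=T$. Given the past, perform step $k=1,\ldots,d$ as follows. If $k$ is odd, draw $T_k$ from the law of $T$ given $X=X_{k-1}$, and put $X_k:=X_{k-1}+\gamma(T_k)$. If $k$ is even, draw $T_k$ from the law of $T$ given $Y=X_{k-1}$, and put $X_k:=X_{k-1}-\gamma(T_k)$. Thus $(X_k,T_k)$ has the law of $(Y,T)$ for odd $k$, and of $(X,T)$ for even $k$.

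Apply Step 1 with $g$ the conditionally most likely residue. It shows that $T_k\equiv T_i\pmod m$ has probability at most $\eta/D$ for each of the $D$ pairs $i<k$. So $T_0,\ldots,T_d$ are distinct modulo $m$ with probability at least $1-\eta$.

Given $X_{k-1}$, the variables $T_k$ and $Z$ are independent. Therefore
\[
\II(Z;X_{k-1})=\II(Z;X_{k-1},T_k)=\II(Z;X_k,T_k)=\II(Z;X_k)+\II(Z;T_k\mid X_k),
\]
and summing over $k$ gives
\begin{equation}\label{e:telescope}
\HH(Z)=\HH(Z\mid X)+\II(Z;X_0)\geq\HH(Z\mid X)+\sum_{k=1}^d\II(Z;T_k\mid X_k).
\end{equation}

Fix $k$ and put $r:=d+1-k$. We claim that $X_k$ and $Z$ nearly determine $T_k$ modulo $u^r$, in the sense that
\begin{equation}\label{e:linnik}
\HH(T_k\bmod u^r\mid X_k,Z)\leq k+\eta rh .
\end{equation}
Indeed, they determine $\xi$ and the class of $X_k-X_0$ modulo $\Lambda(\xi,u)$. Write $s_i:=T_i-\xi$ and apply $G_\xi$. We find that they determine the $k$ sums
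\[
\sum_{i=1}^k(-1)^{i-1}s_i^{\,j}\pmod{u^r},\qquad r\leq j\leq d .
\]
Now reveal $s_1,\ldots,s_k$ modulo $m$, at an entropy cost of at most $k$. With probability at least $1-\eta$ these residues are distinct and nonzero, since $\xi\equiv T_0\pmod m$. In that case, let $(s_i')$ be another tuple with the same residues and the same sums. Subtracting and factoring gives
\[
\sum_{i=1}^k c_{ji}\,(s_i-s_i')\equiv0\pmod{u^r},\qquad c_{ji}\equiv(-1)^{i-1}js_i^{\,j-1}\pmod m,
\]
for $r\leq j\leq d$. By Vandermonde's formula and $m>d$, the determinant of $(c_{ji})$ is prime to $m$. So $s_k\equiv s_k'\pmod{u^r}$, and no entropy remains. In the other case at most $\log u^r=rh$ remains. This proves \eqref{e:linnik}.

It follows that $\II(Z;T_k\mid X_k)\geq\HH(T_k\bmod u^r\mid X_k)-k-\eta rh$. Summed over $k$, the error terms total $D+D\eta h\leq2D\eta h$. Insert these bounds into \eqref{e:telescope}. Then repeat the argument for the walk that starts at $Y$, in which odd and even steps trade roles, and add the two results. By \eqref{e:scale} and $4+\ln d\leq2D$, we get
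\[
2\HH(Z)\geq\kappa(h)+\sum_{r=1}^d\kappa(rh)-4D\eta h\geq(D+1)\kappa(h)-2D^2\eta h .
\]
Combining this with \eqref{e:main}, $\kappa(h)\leq2h$, and \eqref{e:record},
\[
\Phi(n)-\log2\leq\Psi\leq\Phi(n-h)+(D-1)h+D^2\eta h\leq\Phi(n)-D^2\eta h .
\]
This is impossible, because $\eta h\geq1>\log2$.
\end{proof}

\section{Removal of the factor \texorpdfstring{$N^\varepsilon$}{N to the epsilon}}\label{s:eps}

\begin{proof}[Proof of Theorem~\ref{t:curve}]
Fix $\frac12<\theta<\theta_0:=\frac D{2D-1}$ and put $\beta:=1-D(2\theta-1)\in(0,1)$. Let $K(N)<\infty$ be the best constant in
\[
J_N(E,F)\leq K(N)N^\beta(|E||F|)^\theta,\qquad E,F\subset\R^d\text{ finite}.
\]
By Proposition~\ref{p:interp}, it is enough to show that $K$ is bounded. Let
\[
\delta:=\frac1{16d^2(d+1)},\qquad R:=\lfloor N^\delta\rfloor,\qquad M:=R^{4d+4}\leq N^{1/(4d^2)}.
\]
We will prove that, if $N$ is large and $K(N)\geq1$, then
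\begin{equation}\label{e:recursion}
K(N)\leq\big(1+O(1/R)\big)K(\lceil N/m\rceil)\quad\text{for some prime }m\leq M .
\end{equation}
Iterate this until $N$ is small or $K(N)<1$. The lengths decrease at least geometrically, so the product of the factors $1+O(N^{-\delta})$ is bounded, and hence so is $K$.

\smallskip
\noindent\emph{Step 1: nearly extremal sets are dense in a box.}
Let $Q:=[RN]\times[RN^2]\times\cdots\times[RN^d]$. Tile each coset of $\Z^d$ in $\R^d$ by a randomly shifted grid of translates of $Q$. For $t\in[N]$, the points $x$ and $x+\gamma(t)$ share a tile with probability at least $1-d/R$. Moreover, $\sum_i(e_if_i)^\theta\leq(\sum_ie_i\sum_if_i)^\theta$ for non-negative $e_i,f_i$, since $\theta\geq\frac12$. So restricting to subsets of one tile lowers the best constant by a factor of at worst $1-d/R$. Choose nonempty $E,F\subset Q$ with
\begin{equation}\label{e:extremal}
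J_N(E,F)\geq(1-d/R)K(N)N^\beta(|E||F|)^\theta .
\end{equation}
Write $|E||F|=\rho N^{2D}$. By \eqref{e:extremal} and Proposition~\ref{p:crit},
\[
N^{D+1}\rho^\theta\lesssim J_N(E,F)\lesssim N^{D+1+\varepsilon}\rho^{\theta_0}.
\]
Taking $\varepsilon=\delta(\theta_0-\theta)$ gives $\rho\gtrsim1/R$. Since $|E|,|F|\leq|Q|=R^dN^D$, both sets have size $\gtrsim R^{-2d-1}|Q|$.

\smallskip
\noindent\emph{Step 2: dense sets are equidistributed for some prime.}
For each prime $m\leq M$ define
\[
\phi_m(x):=\frac{m^{d^2}\,|E\cap(x+m^d\Z^d)|}{|E|}-1,\qquad x\in\Z^d .
\]
This function has period $m^d$ and mean zero, and $|\phi_m|\leq M^{d^2}$. Let $V_m(E)$ be the mean of $\phi_m^2$. Then $\avg_E\phi_m$ is the mean of $(1+\phi_m)\phi_m$, which equals $V_m(E)$.

For $m\neq m'$, the product $\phi_m\phi_{m'}$ has mean zero by the Chinese remainder theorem. All sides of $Q$ have length at least $N$. So for any $m,m'\leq M$, the average of $\phi_m\phi_{m'}$ over $Q$ differs from its mean by $O(M^{2d^2+2d}/N)=O(M^{-2})$. With $V:=\sum_{m\leq M}V_m(E)$, the Cauchy--Schwarz inequality gives
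\[
V^2=\Big(\avg_E\sum_m\phi_m\Big)^2\leq\frac{|Q|}{|E|}\avg_Q\Big(\sum_m\phi_m\Big)^2\lesssim R^{2d+1}(V+1).
\]
Thus $V\lesssim R^{2d+1}$, and the same is true for $F$. There are $\gtrsim M^{1/2}=R^{2d+2}$ primes up to $M$. We may therefore fix one with $V_m(E)+V_m(F)\lesssim1/R$.

\smallskip
\noindent\emph{Step 3: rescaling.}
Let $\xi$ be a residue modulo $m$, and let $C$ run over the $m^D$ cosets of $\Lambda(\xi,m)$ in $\Z^d$. Each $C$ is a union of classes modulo $m^d$, and the mean of $1+\phi_m$ on $C$ is $m^D|E\cap C|/|E|$. By convexity,
\[
\sum_C|E\cap C|^2\leq(1+V_m(E))\,m^{-D}|E|^2,
\]
and likewise for $F$. Put $C':=C+\gamma(\xi)$. The inequalities of H\"older and Cauchy--Schwarz yield
\begin{align*}
\sum_C\big(|E\cap C||F\cap C'|\big)^\theta&\leq m^{D(1-\theta)}\Big(\sum_C|E\cap C||F\cap C'|\Big)^\theta\\
&\leq\big(1+O(1/R)\big)m^{\beta-1}(|E||F|)^\theta .
\end{align*}
An incidence $(x,t)$ with $t\equiv\xi\pmod m$ and $x\in C$ has $x+\gamma(t)\in C'$. By \eqref{e:rescale}, there are at most $K(N')N'^\beta(|E\cap C||F\cap C'|)^\theta$ of these, where $N':=\lceil N/m\rceil$. Summing over $C$ and over the $m$ residues $\xi$, we obtain
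\[
J_N(E,F)\leq\big(1+O(1/R)\big)K(N')(mN')^\beta(|E||F|)^\theta .
\]
Since $mN'\leq N+M\leq(1+1/R)N$, comparison with \eqref{e:extremal} proves \eqref{e:recursion}.
\end{proof}

\section{Passing from the moment curve to a single polynomial}

\begin{proof}[Proof of Theorem~\ref{t:poly}]
We use the projection from \cite{HKLMY}. No divisibility conditions arise, because \S\ref{s:eps} proves \eqref{e:sets} for subsets of $\R^d$. Write $P(t)=a_0+\pi(\gamma(t))$, where $\pi(x)=a_1x_1+\cdots+a_dx_d$ and $a_d\neq0$. For finite $E,F\subset\Z$, let
\begin{align*}
\widetilde E&:=\{x\in[N]\times\cdots\times[N^{d-1}]\times\R:\pi(x)\in E\},\\
\widetilde F&:=\{y\in[2N]\times\cdots\times[2N^{d-1}]\times\R:a_0+\pi(y)\in F\}.
\end{align*}
Then $|\widetilde E|=N^{D-d}|E|$, $|\widetilde F|=2^{d-1}N^{D-d}|F|$, and $J_N(\widetilde E,\widetilde F)=N^{D-d}J_N^P(E,F)$. For $\frac12<\theta<\frac D{2D-1}$, inequality \eqref{e:sets} therefore gives
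\[
J_N^P(E,F)\lesssim N^{1-d(2\theta-1)}(|E||F|)^\theta,
\]
and Proposition~\ref{p:interp} finishes the proof.
\end{proof}

\section{Examples and the remaining range}\label{s:examples}

The test functions of \cite{HKLMY} show how much room is left. For $f=\one_{\{0\}}$ we have $\|\widetilde A_Nf\|_{\ell^q}=N^{1/q-1}$. For $f=\one_{\gamma([N])}$ we have $\widetilde A_Nf(0)=1$ and $\|f\|_{\ell^p}=N^{1/p}$. So \eqref{e:curve} requires
\[
D\big(\tfrac1p-\tfrac1q\big)\leq\min\big\{\tfrac1p,\,1-\tfrac1q\big\},
\]
which places $(p,q)$ in the closure of $\mathcal T_D$. In the same way, \eqref{e:poly} requires $(p,q)$ to lie in the closure of $\mathcal T_d$. Hence the ranges in Theorems~\ref{t:quad} and~\ref{t:curve} cannot be enlarged except on their boundaries.

At the vertex $p=2-1/D$, interpolating Theorem~\ref{t:curve} with $\|\widetilde A_N\|_{\ell^1\to\ell^\infty}=1/N$ gives $\|\widetilde A_N\|_{\ell^p\to\ell^{p'}}\lesssim_\varepsilon N^{-1/p+\varepsilon}$. This is the critical estimate conjectured in \cite{DHV} for the moment curve. For a single polynomial of degree $d\geq3$, our argument does not reach the exponents between $\mathcal T_D$ and $\mathcal T_d$.

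\end{document}
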